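\documentclass[a4paper,10pt]{article}
\usepackage{amssymb, amsmath, amsthm, cite}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\inv}{\mathrm{inv}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{An Ax--Kochen theorem for zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let
\[ \FF=(F_1,\ldots,F_r) \]
be forms of degrees $d_1,\ldots,d_r$ in $n$ variables over a finite extension $K$ of $\Q_p$, and let $V=V(\FF)\subset\PP^{n-1}$ be the scheme which they define. If $n>\sum d_i^2$ and $p$ is large in terms of the degrees, then $V$ has a $K$-point by the theorem of Ax \& Kochen \cite{AK}. One may then ask whether this point is unique up to rational equivalence. The relevant invariant is the kernel $A_0(V)$ of the degree map on the Chow group $\CH_0(V)$ of zero-cycles. Colliot-Th\'el\`ene \cite[\S12]{CT11} has put forward the triviality of $A_0$ over $p$-adic fields as a possible feature of varieties which are rationally connected in a higher sense. Complete intersections with $n>\sum d_i^2$ are the basic test of this idea.

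In this range the vanishing of $A_0(V)$ has been known for very few degrees. It is classical for quadrics. For smooth intersections of two quadrics it follows from the work of Colliot-Th\'el\`ene, Sansuc \& Swinnerton-Dyer \cite{CSS}, and Madore \cite{Mad} proved it for smooth cubic forms in at least $12$ variables. For a form of degree $d$ one can join two points by a pair of lines, using the Ax--Kochen theorem, but this takes more than $(2d^3+d)/3$ variables. Koll\'ar \& Szab\'o \cite{KS} proved that $A_0=0$ for varieties whose reduction is smooth and separably rationally connected, so the difficulty lies with bad reduction. We shall establish the vanishing for all degrees and arbitrary reduction, outside a finite set of primes.

\begin{theorem} \label{main}
Given $d_1,\ldots,d_r$ there is an integer $p_0$ with the following property. Let $K$ be any finite extension of $\Q_p$ with $p>p_0$, and let $V$ be defined over $K$ by forms of degrees $d_1,\ldots,d_r$ in $n>\sum d_i^2$ variables. Then $\deg:\CH_0(V)\to\Z$ is an isomorphism.
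\end{theorem}

Nothing is assumed about the singularities of $V$. The same proof gives a second result.

\begin{theorem} \label{unram}
Theorem \ref{main} remains true if $K$ is replaced by its maximal unramified extension and the condition on $n$ is weakened to $n>\sum d_i$.
\end{theorem}

The bound in Theorem \ref{main} cannot be lowered in general. If $d$ is prime and $N_d$ is the reduced norm of a central division algebra of degree $d$, then $N_d$ has $d^2$ variables and every closed point of $V(N_d)$ has degree divisible by $d$. Injectivity alone also needs about this many variables. On the hypersurface $x_0N_d=0$, of degree $d+1$, the normalization of any integral curve through $(1:0:\cdots:0)$ maps to $V(N_d)$. Hence the coefficient of this point in a rationally trivial cycle is divisible by $d$, and $A_0\ne0$.

We do not compute $p_0$, and we leave open both the primes $p\le p_0$ and the corresponding question for $R$-equivalence. The analogue of Theorem \ref{unram} over $\mathbb{C}((t))$ has been studied for smooth rationally connected varieties by Pirutka \cite{Pir} and Tian \cite{Tian}, and is proved in that generality in the recent preprint \cite{IHC}. We do not use these results.

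The proof has two parts. The first is a transfer theorem, which carries rational equivalences modulo a prime $\ell$ from a field of Laurent series to a $p$-adic field. Like Denef's proof \cite{Den} of the Ax--Kochen theorem, it rests on toroidalization. Since rational equivalence is not a first-order condition, it is essential that the transfer also allows us to replace the valuations of the parameters by bounded ones. The second part is a Chevalley--Warning theorem for zero-cycles over pseudo algebraically closed fields of characteristic $0$. We deduce it from Smith theory and a theorem of de Fernex, Koll\'ar \& Xu \cite{dFKX}. For the existence of points, the corresponding steps are due to Koll\'ar \cite{Kol} and Colliot-Th\'el\`ene \cite{CT08}.

\section{Some preliminaries}

By a \emph{toroidal family} we mean a morphism $f:\X\to B$ of smooth projective schemes over some $\Z[1/N]$, together with relative strict normal crossings divisors $D=\bigcup D_i$ on $B$ and $E=\bigcup E_j$ on $\X$, subject to two conditions. First,
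\[ f^*D_i=\sum_j A_{ij}E_j , \]
where the matrix $A=(A_{ij})$ has no zero column. Second, the map $f^*\Omega_B(\log D)\to\Omega_\X(\log E)$ is injective on every fibre.

We write $z_i$ and $x_j$ for local equations of $D_i$ and $E_j$, and put $J(y)=\{j:y\in E_j\}$. Near $y$ we have
\[ f^*z_i=u_i\prod_{j\in J(y)}x_j^{A_{ij}} \]
with $u_i$ a unit. For a set $J$ of column indices, $C_J$ denotes the set of linear combinations of the columns in $J$ with strictly positive rational coefficients. For $\beta\in B(R)$ we write $\X_\beta$ for the pull-back of $\X$ to $R$. The maximal ideal and residue field of a local ring will be denoted by $\m$ and $\kappa$.

Fix a prime $\ell$, and a finite field $k$ of characteristic $p\nmid N\ell$ containing a chosen primitive $\ell$th root of unity. Let $K$ be a $p$-adic field with ring of integers $\OO$, residue field $k$ and a chosen uniformizer $\pi$. Put $K'=k((t))$ and $\OO'=k[[t]]$. The following definitions apply equally over $\OO'$, with $t$ in place of $\pi$.

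A \emph{model} is a connected, regular, flat, projective $\OO$-scheme of dimension $2$ whose special fibre is supported on a strict normal crossings divisor. We use resolution of two-dimensional schemes \cite{Lip} freely. An $\OO$-algebra $R$ is \emph{admissible} if it is of one of three kinds:
\begin{itemize}
\item[(a)] the ring of integers $\OO_L$ of a finite extension $L$ of $K$;
\item[(b)] the henselized local ring of a model at a generic point of the special fibre;
\item[(c)] the henselized local ring of a model at a closed point.
\end{itemize}
In case (c) there are regular parameters $s_1,s_2$ such that $\pi$ is a unit times $s_1^{e_1}s_2^{e_2}$, with $e_1>0$ and $e_2\ge0$. We speak of a \emph{node} if $e_2>0$. In every case we put
\[ G(R)=R[1/\pi]^\times/(1+\m), \]
and write $[g]$ for the class of $g$. This group is the product of $\kappa^\times$ and the free abelian group on the parameters which divide $\pi$.

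Let $R_1,R_2$ be admissible, each over $\OO$ or $\OO'$. A \emph{residual isomorphism} $\iota:R_1\approx R_2$ is a $k$-isomorphism of their residue fields, together with an extension to an isomorphism $G(R_1)\to G(R_2)$. It is required to respect the class of the chosen uniformizer, $\pi$ or $t$, and the set of classes of elements of the maximal ideal. There is an obvious residual isomorphism $\OO\approx\OO'$.

Now let $\beta\in B(\OO)$, and let $I_0$ be the set of $i$ for which $\beta$ lies entirely in $D_i$. We call an index $j$ \emph{idle} if $A_{ij}=0$ for all $i\notin I_0$. Let $\beta'\in B(\OO')$ have the same reduction as $\beta$, and suppose that its generic point is not in $D$. Write $a_i$, for $i\notin I_0$, and $a_i'$, for all $i$, for the orders of $z_i(\beta)$ and $z_i(\beta')$. We call $\beta'$ a \emph{companion} of $\beta$ if the following hold.
\begin{itemize}
\item[(C1)] For $i\notin I_0$ the units $z_i(\beta)\pi^{-a_i}$ and $z_i(\beta')t^{-a'_i}$ have the same residue.
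\item[(C2)] Whenever $a'=(a_i')\in C_J$, there are integers $b_j\ge0$ such that
\[ a_i-a_i'=\ell\sum_{j\in J}A_{ij}b_j\quad\mbox{for all } i\notin I_0. \]
\item[(C3)] Whenever $a'\in C_J$ and $i\in I_0$, there is an idle $j\in J$ with $A_{ij}>0$.
\end{itemize}

Suppose that $\iota:R_1\approx R_2$, and that $P_1\in\X(R_1)$ and $P_2\in\X(R_2)$ lie over $\beta$ or $\beta'$, as appropriate. We say that $P_1$ and $P_2$ \emph{match} if their reductions correspond under $\iota$, with image $y\in\X$ say, and if for every non-idle $j\in J(y)$ the quotient
\[ \iota[x_j(P_1)]\,/\,[x_j(P_2)] \]
is an integral power of $[\pi]^\ell$ or $[t]^\ell$. This makes sense because a non-idle $x_j$ divides some $f^*z_i$ with $i\notin I_0$. The condition does not depend on the local equations, and it is symmetric and transitive.

We can now state the transfer theorem, which holds for any toroidal family. Let $X$ and $X'$ be the generic fibres of $\X_\beta$ and $\X_{\beta'}$.

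\begin{theorem} \label{transfer}
Let $\beta'$ be a companion of $\beta$, and let $P,Q\in\X_\beta(\OO)$ match $P',Q'\in\X_{\beta'}(\OO')$ respectively. If $P'$ and $Q'$ are rationally equivalent on $X'$, then $P-Q\in\ell\,\CH_0(X)$.
\end{theorem}

\section{Proof of Theorem \ref{transfer}}

We begin with a variant of the logarithmic Hensel lemma used in \cite{Den}.

\begin{lemma} \label{hensel}
Let $R$ be a henselian local domain over $\Z[1/N]$, let $\beta\in B(R)$, and let $y\in\X_\beta(\kappa)$. Let $\xi_j\in\m$ for $j\in J(y)$. Suppose that for every $D_i$ through $f(y)$ we have
\[ z_i(\beta)=\tilde u_i\prod_j\xi_j^{A_{ij}} \]
for some lift $\tilde u_i\in R$ of $u_i(y)$. Then there is a point $P\in\X_\beta(R)$ with reduction $y$ and with $x_j(P)\in\xi_j(1+\m)$ for all $j\in J(y)$. Moreover there is a smooth $R$-scheme $\W\to\X_\beta$, with a $\kappa$-point $o$, such that these points $P$ are exactly the images of the sections of $\W$ through $o$.
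\end{lemma}

\begin{proof}
Complete the $x_j$ and the $z_i$ to systems of \'etale coordinates at $y$ and $f(y)$, taking the new coordinates to be units. Put $A_{ij}=0$ if either index is new. For a new $x_j$ let $\xi_j$ lift $x_j(y)$, and for a new $z_i$ put $u_i=f^*z_i$ and $\tilde u_i=z_i(\beta)$.

Over $R$, adjoin to the coordinate neighbourhood of $y$ invertible variables $w_j$ subject to $x_j=\xi_jw_j$. The result is \'etale over the torus with coordinates $w_j$. Let $o$ be the point above $y$ with all $w_j=1$, and let $\W$ be given by the equations
\[ u_i\prod_j w_j^{A_{ij}}=\tilde u_i \]
for those $i$ with $z_i(\beta)\ne0$. Their logarithmic Jacobian at $o$ is the matrix expressing the corresponding $d\log f^*z_i$ in terms of the $d\log x_j$. Its rows are independent, so $\W$ is smooth at $o$.

On $\W$ we have $f^*z_i=z_i(\beta)$ for every $i$. As the $z_i$ are \'etale coordinates, $\W$ maps into $\X_\beta$ once we shrink it around $o$. Sections through $o$ exist because $R$ is henselian, and they give points of the required shape. Conversely any such point satisfies the equations of $\W$, by cancellation in $R$.
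\end{proof}

Fix a homomorphism $\chi:\CH_0(X)\to\Z/\ell$. For a point $P\in X(L)=\X_\beta(\OO_L)$ we write $\chi(P)$ for the value of $\chi$ on the push-forward of $P$. Extending $L$ thus multiplies $\chi(P)$ by the degree of the extension. Our aim is to carry $\chi$ over to $X'$.

If $R$ is admissible then $1+\m$ consists of $\ell$th powers. So an element $\alpha=\sum g\otimes g'$ of $G(R)\otimes G(R)$ determines a sum of symbols $\sum(g,g')$ in $\Br(R[1/\pi])[\ell]$. By a \emph{specialization} of $R$ we mean a local $\OO$-homomorphism $\rho:R\to\OO_L$. We write $\alpha(\rho)\in\Z/\ell$ for the invariant of $\sum(\rho g,\rho g')$ over $L$. The same notation is used over $\OO'$. Since $\ell\ne p$ these invariants are computed by the tame symbol, and so they are preserved by residual isomorphisms.

We shall quote three standard results.
\begin{itemize}
\item[(L)] If $\Gamma$ is a smooth projective connected curve over a $p$-adic field, every homomorphism $\Pic(\Gamma)\to\Z/\ell$ is given on closed points by $Q\mapsto\inv\,\alpha(Q)$ for some $\alpha\in\Br(\Gamma)[\ell]$. This is Lichtenbaum's duality theorem \cite{Lic}.
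\item[(P)] If $R$ is of kind (c), every element of $\Br(R[1/\pi])[\ell]$ comes from $G(R)\otimes G(R)$. This follows from the Gysin sequences for $s_1$ and $s_2$, by purity \cite{Fuj}.
\item[(R)] If $R$ is of kind (c), and $\omega\in H^3(\mathrm{Frac}\,R,\mu_\ell^{\otimes2})$, then the invariants of the residues of $\omega$ at the height one primes of $R$ have sum zero \cite[\S1]{Kato}.
\end{itemize}

Suppose that $R$ is of kind (b) or (c) and that $P\in\X_\beta(R)$. Then $P$ is defined on an \'etale neighbourhood. So after changing the model which gives $R$, we may assume that $P$ comes from a morphism of that model to $\X_\beta$. Applying (L) to its generic fibre, and then (P), we obtain the following.

\begin{lemma} \label{symbol}
Let $R$ be of kind {\rm(c)} over $\OO$, and let $P\in\X_\beta(R)$. Then there is an $\alpha\in G(R)\otimes G(R)$ such that $\chi(\rho P)=\alpha(\rho)$ for every specialization $\rho$ of $R$.
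\end{lemma}

\begin{lemma} \label{invariance}
If $P_1\in\X_\beta(\OO_{L_1})$ and $P_2\in\X_\beta(\OO_{L_2})$ match under some $\iota:\OO_{L_1}\approx\OO_{L_2}$, then $\chi(P_1)=\chi(P_2)$.
\end{lemma}

\begin{proof}
We proceed in four stages. Throughout, $\varpi$ denotes a uniformizer of $L$, and a superscript $h$ denotes henselization at the origin of the special fibre.

(i) For $P\in\X_\beta(\OO_L)$ with given reduction, $\chi(P)$ depends only on the sets $x_j(P)(1+\m)$. Indeed two points with the same data come from sections of $\W$ through $o$. In \'etale coordinates centred at $o$ these are vectors $\mathbf v_1,\mathbf v_2$ with entries in $\m$. The vector $\mathbf v_1+s(\mathbf v_2-\mathbf v_1)/\varpi$ defines a point over $R=\OO_L[s]^h$, which gives our two points at $s=0$ and $s=\varpi$. Both specializations induce the identity on $G(R)=G(\OO_L)$, so Lemma \ref{symbol} proves the claim.

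(ii) We may replace the idle coordinates of $P$ by $0$. For over the same ring $R$ we can apply Lemma \ref{hensel} with $\xi_j=s\,x_j(P)/\varpi$ for idle $j$, and $\xi_j=x_j(P)$ otherwise. Its hypothesis holds, since idle indices occur only in the equations with $z_i(\beta)=0$. We then compare $s=\varpi$ with $s=0$, using Lemma \ref{symbol} and (i). From now on all idle coordinates are $0$, and $j$ runs over the non-idle indices.

(iii) We may assume that $L_1=L_2$ and that $\iota$ is the identity. To see this, take uniformizers with $\iota[\varpi_1]=[\varpi_2]$. Let $\OO_\kappa$ be the unramified extension of $\OO$ with the common residue field $\kappa$. There is a unit $c\in\OO_\kappa$ such that $\pi=c(1+w_i)\varpi_i^e$, with $w_i$ in the maximal ideal of $\OO_{L_i}$, for $i=1,2$. The ring
\[ R=\big(\OO_\kappa[s,w]/(\pi-c(1+w)s^e)\big)^h \]
is of kind (c). The specializations $(s,w)\mapsto(\varpi_i,w_i)$ induce isomorphisms $G(R)\to G(\OO_{L_i})$ which are compatible with $\iota$. Lemma \ref{hensel} gives a point over $R$ whose coordinates have the classes $[x_j(P_1)]$. By Lemma \ref{symbol} and (i), its specialization to $L_2$ has the same value of $\chi$ as $P_1$, and may be used in place of $P_1$.

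(iv) We now have a single field $L$, with normalized valuation $v$, and
\[ [x_j(P_2)]=[x_j(P_1)][\pi]^{\ell b_j}. \]
As both points lie over $\beta$, we have $\sum_jA_{ij}b_j=0$ for $i\notin I_0$. We are free to extend $L$ by any degree prime to $\ell$. So we may assume that $v(x_j(P_1))$ and $v(x_j(P_2))$ exceed $2|b_j|$. Choose $q\in\{\ell v(\pi)+2,\ell v(\pi)+3\}$ prime to $\ell$, and put
\[ R=\big(\OO_L[s_1,s_2]/(s_1s_2-\varpi)\big)^h,\qquad \xi_j=x_j(P_1)(s_1^q/\varpi)^{b_j}. \]
The exponents of $s_1$ and $s_2$ in $\xi_j$ are
\[ v(x_j(P_2))+(q-1-\ell v(\pi))b_j\quad\mbox{and}\quad v(x_j(P_1))-b_j . \]
Both are positive, so Lemma \ref{hensel} provides a point over $R$.

Some extension of $L$ of degree prime to $\ell$ contains $q$th roots of $\varpi$ and $\pi$. Over it we may specialize $s_1$ to $\varpi^{1/q}$ or to $\varpi^{1/q}(\pi^{1/q})^\ell$, since both have valuation strictly between $0$ and $v(\varpi)$. The resulting points have the data of $P_1$ and $P_2$ respectively. The two maps on $G(R)$ agree modulo $\ell$th powers, so Lemma \ref{symbol} and (i) give $\chi(P_1)=\chi(P_2)$.
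\end{proof}

\begin{lemma} \label{partner}
Let $R'$ be admissible over $\OO'$, and let $P'\in\X_{\beta'}(R')$. Then there are an admissible $\OO$-algebra $R$ of the same kind, a residual isomorphism $\iota:R\approx R'$, and a point $P\in\X_\beta(R)$ which matches $P'$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the residue field of $R'$. If $\kappa$ is finite, define $\OO_\kappa$ as above. Otherwise $\kappa$ is finite and separable over some $k(\tau)$, and we let $\OO_\kappa$ be the corresponding unramified extension of the henselization of $\OO[\tau]_{(\pi)}$. Write $[t]=\bar c\prod[s_i']^{e_i}$ in terms of the regular parameters of $R'$. We obtain $R$ by adjoining to $\OO_\kappa$ one variable $s_i$ for each parameter, imposing $\pi=c\prod s_i^{e_i}$ for a lift $c$ of $\bar c$, and henselizing. This also defines $\iota$.

Let $y$ be the reduction of $P'$, and put $J=J(y)$. For $j\in J$ the element $x_j(P')$ is a unit times a monomial in the $s_i'$, of total degree $\nu_j>0$ say. Comparing degrees gives $A\nu=(\sum e_i)a'$, so that $a'\in C_J$. Take $b_j$ as in (C2). Put $\xi_j=0$ for idle $j$, and otherwise choose $\xi_j\in\m$ with
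\[ \iota[\xi_j]=[x_j(P')][t]^{\ell b_j}. \]
The hypothesis of Lemma \ref{hensel} holds for $i\notin I_0$ by (C1) and (C2), and for $i\in I_0$ by (C3). That lemma supplies $P$.
\end{proof}

For a finite extension $L'$ of $K'$ and $P'\in X'(L')$ we may now define
\[ \chi'(P')=\chi(P), \]
where $P$ is any matching point over $\beta$. By Lemma \ref{invariance} the choice does not matter. If $\OO_L\approx\OO_{L'}$, the construction in Lemma \ref{partner}, made over $L$, pairs any finite extension of $L'$ with an extension of $L$ of the same degree. Hence extending $L'$ multiplies $\chi'(P')$ by the degree, and $\chi'$ is a homomorphism on the group of zero-cycles of $X'$. It remains to show that it respects rational equivalence.

\begin{lemma} \label{special}
Let $R$ be of kind {\rm(c)} over $\OO$, and let $L'$ be finite over $K'$. Let $\sigma:G(R)\to G(\OO_{L'})$ be a homomorphism which extends a $k$-embedding of residue fields, takes $[\pi]$ to $[t]$, and takes each parameter dividing $\pi$ to a class of positive valuation. Then there are a specialization $\rho:R\to\OO_L$ and a residual isomorphism $\OO_L\approx\OO_{L'}$ whose composite induces $\sigma$.
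\end{lemma}

\begin{proof}
The completion of $R$ is $\OO_\kappa[[s_1,s_2]]/(\pi-Us_1^{e_1}s_2^{e_2})$ for some unit power series $U$. Let $\kappa'$ be the residue field of $L'$ and $\varpi'$ a uniformizer, and write $\sigma[s_i]=\bar c_i[\varpi']^{n_i}$. Substitute $s_i=c_i\varpi^{n_i}$, where $c_i\in\OO_{\kappa'}$ lifts $\bar c_i$, taking $s_2=0$ if $e_2=0$. The quotient of $\OO_{\kappa'}[[\varpi]]$ by the resulting relation is a complete discrete valuation ring with uniformizer $\varpi$, in which $\pi\ne0$. This is $\OO_L$, and $[\varpi]\mapsto[\varpi']$ is the required residual isomorphism.
\end{proof}

Let $g:\Gamma\to X'$ be a morphism from a regular projective integral curve over $K'$. Choose a model $\G$ of $\Gamma$ over $\OO'$ on which $g$ extends to a morphism to $\X_{\beta'}$. We shall attach sums of symbols to the closed points of $\G$ and to the components of its special fibre.

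Let $y$ be a closed point, with henselized local ring $R'_y$. Apply Lemma \ref{partner} to the point $g$ over $R'_y$, then apply Lemma \ref{symbol}, and carry the resulting element back by $\iota$. This gives $\alpha_y\in G(R'_y)\otimes G(R'_y)$. If $\rho'$ is a specialization of $R'_y$, Lemma \ref{special} applies to $\sigma=\rho'\iota$, and the two specialized points match. Therefore
\begin{equation} \label{aty}
\chi'(\rho'g)=\alpha_y(\rho').
\end{equation}

Next let $C$ be a component, with henselized local ring $R'_C$. Lemma \ref{partner} gives $\iota:R\approx R'_C$ and a matching point $P$. We may assume that $P$ comes from a morphism $\G_1\to\X_\beta$, where $\G_1$ is a model over $\OO$ and $R$ belongs to one of its components. This component is a smooth projective curve with function field $k(C)$, so we identify it with $C$. The two maps $C\to\X$ then agree. By (L), $\chi$ is represented on the generic fibre $\Gamma_1$ of $\G_1$ by a Brauer class. By the Merkurjev--Suslin theorem \cite{MS} this class is a sum of symbols $\sum(\psi,\psi')$ of rational functions on $\Gamma_1$. We put
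\[ \alpha_C=\sum\iota[\psi]\otimes\iota[\psi']\in G(R'_C)\otimes G(R'_C). \]

A closed point $y\in C$ determines a valuation of rank two on $K'(\Gamma)$. Let $M_{C,y}$ be the corresponding henselization, which contains both $R'_y$ and $R'_C$.

\begin{lemma} \label{branch}
The elements $\alpha_y$ and $\alpha_C$ have the same image in $\Br(M_{C,y})$.
\end{lemma}

\begin{proof}
Let $G_y$ be the quotient of $G(R'_C)$ by the functions on $C$ which take the value $1$ at $y$. Through $\iota$ it is also a quotient of $G(R)$. Our symbols over $M_{C,y}$ depend only on classes in $G_y$.

On either model, choose regular parameters $s,s'$ at $y$ such that $s$ defines $C$. Blow up $y$, then the point above $y$ on the strict transform of $C$, and so on. After $m\ge1$ steps we reach a node with parameters $s/s'^m$ and $s'$, and its group $G$ is $G_y$. For large $m$ any given non-zero function becomes a unit times a monomial at this node. It lies in the maximal ideal if its rank two valuation is positive.

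On $\G_1$ we continue until all the $\psi,\psi'$ are units times monomials, and call the henselized local ring $R_1$. On $\G$ we continue until the classes in $G_y$ of the two parameters of $R_1$ are represented in the maximal ideal, and call the henselized local ring $R_1'$.

Let $\rho'$ be any specialization of $R_1'$. Lemma \ref{special} gives a corresponding specialization $\rho$ of $R_1$, and we claim that $\rho P$ and $\rho'g$ match. Both reduce to the image of $y$ in $\X$. Let $E_j$ pass through this image, with $j$ not idle. If $E_j$ contains the image of $C$, the required relation between $x_j(P)$ and $x_j(g)$ already holds in $G(R'_C)$. If it does not, both are units along $C$ with the same restriction to $C$. This proves the claim, and so
\[ \chi'(\rho'g)=\chi(\rho P)=\alpha_C(\rho'). \]
By (\ref{aty}) the Brauer class of $\alpha_C-\alpha_y$ on $R'_1[1/t]$ therefore vanishes under every specialization.

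In terms of the parameters $s_1,s_2$ of $R_1'$ this class has the shape
\[ (\gamma_1,s_1)+(\gamma_2,s_2)+c\,(s_1,s_2),\qquad \gamma_i\in\kappa^\times,\quad c\in\Z/\ell . \]
The completion of $R_1'$ is $\kappa[[s_1,s_2]]$. So for any $\eta_i\in\kappa^\times$ and $n_i>0$ there is a specialization to $\kappa[[\varpi]]$ with $s_i\mapsto\eta_i\varpi^{n_i}$. It follows that
\[ \gamma_1^{n_1}\gamma_2^{n_2}\big((-1)^{n_1n_2}\eta_1^{n_2}\eta_2^{-n_1}\big)^c \]
is always an $\ell$th power in $\kappa$. Varying $\eta_1$ with $n_1=n_2=1$ gives $c=0$. The choices $(n_1,n_2)=(1,\ell)$ and $(\ell,1)$ then show that $\gamma_1$ and $\gamma_2$ are $\ell$th powers. Hence the class is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Let $\phi\in K'(\Gamma)^\times$, and apply (R) to $\phi\cup\alpha_y$ over $R'_y$. The height one primes not containing $t$ correspond to the closed points $Z$ of $\Gamma$ which specialize to $y$. The others correspond to the components $C$ through $y$. By (\ref{aty}) and Lemma \ref{branch} we obtain
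\[ \sum_{Z\to y}\mathrm{ord}_Z(\phi)\,\chi'(g_*Z)+\sum_{C\ni y}\inv_y\,\partial_C(\phi\cup\alpha_C)=0, \]
where the residue $\partial_C(\phi\cup\alpha_C)$ lies in $\Br(k(C))$. We now sum over $y$. The contribution of each $C$ vanishes, by the reciprocity law for the global field $k(C)$. Hence $\chi'(g_*\mathrm{div}\,\phi)=0$.

Thus $\chi'$ factors through $\CH_0(X')$, and for the points in the theorem we have
\[ \chi(P)=\chi'(P')=\chi'(Q')=\chi(Q). \]
Since $\chi$ was arbitrary, $P-Q$ is divisible by $\ell$.
\end{proof}

\section{Forms over pseudo algebraically closed fields}

We return to the scheme $V=V(\FF)$. Linear forms can be eliminated without disturbing either of the inequalities $n>\sum d_i$ and $n>\sum d_i^2$. We therefore assume from now on that $r\ge1$ and that every $d_i\ge2$, and we put $\delta=\prod d_i!$. In this section $k$ is an arbitrary field of characteristic $0$. Our first lemma is essentially due to Roitman; see also \cite{CL}.

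\begin{lemma} \label{torsion}
If $n>\sum d_i$ and $P,Q\in V(k)$, then $\delta(P-Q)=0$ in $\CH_0(V)$.
\end{lemma}

\begin{proof}
The section $\FF$ of $\bigoplus\OO(d_i)$ defines a refined Gysin map $\gamma:\CH_r(\PP^{n-1})\to\CH_0(V)$ \cite[Chapters 6 and 14]{Ful}. For an $r$-cycle $W$, the class $\gamma(W)$ is represented on $|W|\cap V$ and has degree $d_1\cdots d_r\deg W$.

Take $P=(1:0:\cdots:0)$ and write $F_i=\sum_{j=1}^{d_i}x_1^{d_i-j}F_{ij}(x_2,\ldots,x_n)$. There are at most $n-1-r$ forms $F_{ij}$ with $j<d_i$, and we add linear forms to reach exactly this number. Their localized top Chern class on $\PP^{n-2}$ is represented by an $(r-1)$-cycle of degree $\prod(d_i-1)!$ supported on their common zeros. Let $W$ be the cone over it with vertex $P$. Then $|W|\cap V$ is also a cone with vertex $P$, whence $\gamma(W)=\delta P$. But the class of $W$ in $\CH_r(\PP^{n-1})$ does not depend on $P$.
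\end{proof}

We next recall the construction of Tsen and Lang \cite{Lang}. Let $\Gamma$ be a smooth projective geometrically connected curve over $k$, with function field $M$. Let $V$ be defined over $M$, and let $P,Q\in V(M)$. Choose a divisor $H>0$ such that $H^0(\Gamma,H)$ contains the coefficients of $\FF$ and coordinates for $P$ and $Q$. Put
\[ h(e)=\dim H^0(\Gamma,eH)=e\deg H+O(1). \]
The zeros of $\FF$ in $H^0(\Gamma,eH)^n$ form a projective $k$-scheme $V_e$. It is defined in $nh(e)$ variables by $h(d_ie+1)$ forms of degree $d_i$, for $1\le i\le r$. A closed point $Z$ of $V_e$ gives a point of $V$ over the field $k(Z)\otimes_kM$, and hence a zero-cycle on $V$. This induces a homomorphism
\[ \theta:\CH_0(V_e)\to\CH_0(V). \]
For if $T\to V_e$ is a morphism from a smooth projective curve, the tautological zero of $\FF$ gives a rational map from $T_M$ to $V$. This map is defined at all points which come from closed points of $T$, and it extends to a morphism. Principal divisors on $T$ therefore go to rationally trivial cycles. By construction $\theta$ takes $k$-points to $M$-points, and $P$ and $Q$ are images of $k$-points.

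\begin{lemma} \label{closed}
If $k$ is algebraically closed and $n>\sum d_i$, then any two points of $V(M)$ are rationally equivalent.
\end{lemma}

\begin{proof}
For large $e$ the number of equations of $V_e$ is less than the dimension of the ambient projective space. So $V_e$ is connected \cite[\S3.3]{Laz}. Hence $A_0(V_e)$ is generated by images of Jacobians, and is divisible. Its image under $\theta$ is generated by differences of $M$-points, so it is killed by $\delta$. This image must therefore be zero.
\end{proof}

A field is \emph{pseudo algebraically closed}, or PAC, if every geometrically integral variety over it has a rational point. Algebraic extensions of PAC fields are PAC, and so are infinite ultraproducts of finite fields \cite{FJ}.

\begin{lemma} \label{stratum}
Let $V$ be defined over a PAC field $k$, with $n>\sum d_i$. Let $g:S\to V$ be a morphism from a smooth projective geometrically connected $k$-variety. Then $g(P)$ and $g(Q)$ are rationally equivalent for all $P,Q\in S(k)$.
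\end{lemma}

\begin{proof}
By Bertini's theorem we may assume that $S$ is a curve. By Lemma \ref{closed} the generic point of $S$ and the constant point $P$ have rationally equivalent images in $V$ over $\bar k(S)$. The same then holds over $k_1(S)$, for some finite extension $k_1$ of $k$. Specializing this relation at the closed points of $S_{k_1}$ \cite[\S20.3]{Ful}, we see that $g_*$ vanishes on $\Pic^0(S_{k_1})$.

Let $\mathrm{Jac}$ be the Jacobian of $S$. The fibres of the norm from the Weil restriction of $\mathrm{Jac}_{k_1}$ to $\mathrm{Jac}$ are geometrically powers of $\mathrm{Jac}$. Those above $k$-points therefore have $k$-points. As $S(k)\ne\emptyset$, this shows that $P-Q$ is the norm of an element of $\Pic^0(S_{k_1})$. Hence $g_*(P-Q)=0$.
\end{proof}

\begin{theorem} \label{pac}
Let $V$ be defined over a PAC field $k$ of characteristic $0$, with $n>\sum d_i$. Then any two points $P,Q\in V(k)$ are rationally equivalent.
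\end{theorem}

\begin{proof}
By restriction and corestriction it suffices to work over the fixed field of a Sylow subgroup, one prime at a time. So we may assume that $\mathrm{Gal}(\bar k/k)$ is a pro-$\ell$ group.

A smooth complete intersection of our multidegree has positive dimension, and so has two $k$-points. After a linear change of variables we obtain one, $V(\mathbf G)$ say, through $P$ and $Q$. The general member of the pencil $(1-\lambda)\FF+\lambda\mathbf G$ is then a smooth Fano variety, and so is rationally connected. Resolving the closure of the generic member, we obtain a smooth $k$-variety $Y$, projective and flat over the $\lambda$-line. We may arrange that the reduced fibre $Y_0$ is a strict normal crossings divisor. It maps to $V$, and the constant sections $P$ and $Q$ meet it in $k$-points $P_0$ and $Q_0$ above $P$ and $Q$.

By a theorem of de Fernex, Koll\'ar \& Xu \cite[Theorem 4]{dFKX}, the dual complex of such a degeneration of smooth rationally connected varieties is contractible over $\bar k$. Its barycentric subdivision is the order complex of the set of strata of $Y_0\otimes\bar k$, ordered by inclusion. Here the strata are the irreducible components of intersections of components. The Galois group acts through a finite $\ell$-group, and the fixed set is the order complex of the Galois stable strata. By Smith theory \cite[Chapter III]{Bre}, the fixed set of an $\ell$-group on a finite contractible complex is acyclic modulo $\ell$. In particular it is connected.

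The smallest strata containing $P_0$ and $Q_0$ are stable. They are therefore joined by a chain of stable strata, each containing or contained in the next. A stable stratum is a smooth projective geometrically connected $k$-variety, so consecutive strata in the chain have a $k$-point in common. Lemma \ref{stratum} completes the proof.
\end{proof}

\begin{corollary} \label{function}
Let $M=k(\Gamma)$ as above, with $k$ a PAC field. If $V$ is defined over $M$ and $n>\sum d_i^2$, then any two points of $V(M)$ are rationally equivalent.
\end{corollary}

\begin{proof}
For large $e$ we have $nh(e)>\sum d_ih(d_ie+1)$. So we may apply Theorem \ref{pac} to $V_e$, and then apply $\theta$.
\end{proof}

\section{Forms over $p$-adic fields}

In the situation of Theorem \ref{main}, $V$ has a $K$-point $P_0$ once $p$ is large \cite{AK,Lang}. The bound is independent of $K$. This is because an ultraproduct of $p$-adic fields with $p\to\infty$ is elementarily equivalent to the ultraproduct of the corresponding fields $k((t))$, whatever the ramification.

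The group $A_0(V)$ is then generated by the push-forwards of the cycles $P-P_0$, where $P\in V(L)$ and $L$ is finite over $K$. It is killed by $\delta$, by Lemma \ref{torsion}. So it will suffice to prove the following for each prime $\ell\mid\delta$: if $p$ is large enough, then
\begin{equation} \label{goal}
P-Q\in\ell\,\CH_0(V)
\end{equation}
for all $K$, all $\FF$ and all $P,Q\in V(K)$. For then $A_0(V)=\delta A_0(V)=0$.

Suppose on the contrary that there is a sequence of counterexamples $(K,\FF,P,Q)$ with $p\to\infty$. Restricting to a linear space through $P$ and $Q$, we may assume that $n=\sum d_i^2+1$. Any $F_i$ which vanishes identically may be replaced by a non-zero form vanishing at $P$ and $Q$. We may also assume that $K$ contains the $\ell$th roots of unity, since adjoining them is an extension of degree prime to $\ell$. The contradiction will be reached as follows.

\medskip
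\noindent{\bf Step 1:} We place all the counterexamples in one toroidal family, and approximate each of them by a general member of the family.

\medskip
\noindent{\bf Step 2:} We replace the valuations of the approximations by fixed ones, and use Corollary \ref{function} to obtain rationally equivalent points over $k((t))$.

\medskip
\noindent{\bf Step 3:} We check that Theorem \ref{transfer} applies after a ramified extension of $K$.

\subsection*{Step 1}

Let $B_0$ be the product over $\Q$ of the projective spaces of forms of degrees $d_1,\ldots,d_r$, and let $\X_0\subset\PP^{n-1}\times B_0$ be the universal zero scheme. By Abramovich, Denef \& Karu \cite[Theorem 1.1]{ADK} there are projective birational morphisms $\X\to\X_0$ and $B\to B_0$ from smooth varieties, such that $f:\X\to B$ is a toroidal morphism for strict normal crossings divisors $E\supset f^{-1}(D)$ and $D$.

In characteristic $0$ this makes $f^*\Omega_B(\log D)\to\Omega_\X(\log E)$ injective on fibres. We discard the components of $E$ which are not in $f^{-1}(D)$. The map factors through the new sheaf $\Omega_\X(\log E)$, and so remains injective on fibres. Spreading out over some $\Z[1/N]$, we obtain a toroidal family. We may assume that $p\nmid N\ell$ throughout our sequence.

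Choose a dense open set $B^\circ\subset B_\Q-D$ which embeds in $B_0$. We take it so small that over any of its points the fibres of $\X$ and $\X_0$ are smooth and geometrically integral, and the morphism between them is birational.

The triples $(\FF,P,Q)$, with $P\ne Q$ zeros of $\FF$, form a smooth geometrically integral variety. So the $K$-points of any dense open subset are $p$-adically dense. Hence a given counterexample is a limit of triples which lift to points $\hat\beta\in B^\circ(K)$ and $\hat P,\hat Q\in\X(K)$ above $\hat\beta$. By compactness we may assume that these lifts converge, to $\beta\in B(\OO)$ and to two points of $\X_\beta(\OO)$. The generic fibre $X$ of $\X_\beta$ maps to $V$, and the two points map to $P$ and $Q$. We denote them by $P$ and $Q$ as well.

Define $I_0$ and the idle indices by means of $\beta$. Let $\hat a$, $\nu$ and $\mu$ be the vectors of orders of the $z_i(\hat\beta)$, the $x_j(\hat P)$ and the $x_j(\hat Q)$. Thus $A\nu=A\mu=\hat a$. We fix an approximation so close that the following hold.
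\begin{itemize}
\item[(A1)] The points $\hat\beta,\hat P,\hat Q$ have the same reductions as $\beta,P,Q$. Each non-zero value $z_i(\beta)$, $x_j(P)$ or $x_j(Q)$ has the same class in $G(\OO)$ as its approximation.
\item[(A2)] Whenever $\hat a\in C_J$ and $i\in I_0$, there is an idle $j\in J$ with $A_{ij}>0$.
\end{itemize}
To see that (A2) can be arranged, write $\hat a$ as a positive combination of the columns in $J$. By (A1) the coefficient of a non-idle column is at most $\max_{i\notin I_0}a_i$. On the other hand, for $i\in I_0$ the entry $\hat a_i$ tends to infinity as $\hat\beta\to\beta$.

\subsection*{Step 2}

Let $N_0\ge1$ kill the torsion in the cokernel of every matrix formed from columns of $A$. To each counterexample we attach the set $\{J:\hat a\in C_J\}$, the supports of $\nu$ and $\mu$, and the classes of $\nu$ and $\mu$ modulo $\ell N_0$. There are finitely many possibilities, so we may assume that these data are constant along the sequence. Let $a',\nu',\mu'$ be the vectors $\hat a,\nu,\mu$ of its \emph{first} member.

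Let $k_\infty$ be a non-principal ultraproduct of the residue fields $k$. It is a PAC field of characteristic $0$. The reductions of $\hat\beta,\hat P,\hat Q$ define $k_\infty$-points of $B$ and $\X$. Choose local equations for the components of $D$ and $E$ through these points. They serve for almost all members of the sequence, in the sense of the ultrafilter. The residues of
\begin{equation} \label{leading}
z_i(\hat\beta)\pi^{-\hat a_i},\qquad x_j(\hat P)\pi^{-\nu_j},\qquad x_j(\hat Q)\pi^{-\mu_j}
\end{equation}
then define elements $c_i,\xi_j,\eta_j$ of $k_\infty^\times$.

Let $R$ be the henselization of $k_\infty[t]$ at $t=0$. Choose $\beta'\in B(R)$ with the prescribed reduction and with
\[ z_i(\beta')\in c_it^{a_i'}(1+tR). \]
In \'etale coordinates such points range over a product of infinite sets, so we can take the generic point of $\beta'$ in $B^\circ$. We have $A\nu'=A\mu'=a'$. Moreover the $\xi_j$ and the $\eta_j$ satisfy the relations with the $c_i$ which come from $f(\hat P)=f(\hat Q)=\hat\beta$. So Lemma \ref{hensel} gives $P',Q'\in\X_{\beta'}(R)$ with the prescribed reductions and with
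\[ x_j(P')\in\xi_jt^{\nu_j'}(1+tR),\qquad x_j(Q')\in\eta_jt^{\mu'_j}(1+tR). \]

All three points are defined over the function field $M\subset\mathrm{Frac}\,R$ of a geometrically connected curve over $k_\infty$. By Corollary \ref{function}, $P'$ and $Q'$ have rationally equivalent images in the fibre of $\X_0$ over $M$. Since $\CH_0$ is a birational invariant of smooth projective varieties \cite[Proposition 6.3]{CC}, they are rationally equivalent in the fibre of $\X$.

This relation spreads out over a finitely generated subring of $M$. After inverting one element of that subring, it holds in the fibre above every field-valued point. Now the ultraproduct of the rings $k[[t]]$ is a henselian local domain containing $k_\infty[t]$, with $t$ in its maximal ideal, and so it contains $R$. For almost all members of our sequence we therefore obtain points
\[ \beta'\in B(k[[t]]),\qquad P',Q'\in\X_{\beta'}(k[[t]]), \]
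such that $P'$ and $Q'$ are rationally equivalent over $k((t))$. These points have the same reductions as $\hat\beta,\hat P,\hat Q$. Their coordinates have orders $a',\nu',\mu'$, and their leading coefficients are the residues of (\ref{leading}). We fix one such member.

\subsection*{Step 3}

Let $m\equiv1\pmod{\ell N_0}$ be large, and put $K_m=K(\pi^{1/m})$, with uniformizer $\pi^{1/m}$. Passing to $K_m$ multiplies all orders by $m$, and changes neither the residue field nor the leading coefficients. We claim that $\beta'$ is a companion of $\beta$ over $K_m$.

Condition (C1) follows from (A1). If $a'\in C_J$ then also $\hat a\in C_J$, so (C3) follows from (A2). For (C2) it suffices to solve
\begin{equation} \label{lattice}
\ell\sum_{j\in J}A_{ij}b_j=m\hat a_i-a_i'\quad\mbox{for all } i
\end{equation}
in non-negative integers. The right-hand vector is divisible by $\ell N_0$ and lies in the rational span of the columns in $J$. By the choice of $N_0$ there is an integer solution. Since $\hat a$ and $a'$ lie in $C_J$, there is also a rational solution all of whose entries tend to infinity with $m$. The integer solutions form a coset of a fixed lattice which spans the solutions of the homogeneous system. So one of them lies within a bounded distance of the rational solution, and it is non-negative for large $m$. This solves (\ref{lattice}) and proves the claim.

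We have $m\nu\equiv\nu'$ and $m\mu\equiv\mu'\pmod\ell$. Together with (A1), this shows that $P$ and $Q$ match $P'$ and $Q'$. Theorem \ref{transfer} now gives $P-Q\in\ell\,\CH_0(X_{K_m})$. Pushing forward to $V$ we find that $m(P-Q)\in\ell\,\CH_0(V)$. As $m$ is prime to $\ell$, (\ref{goal}) holds for the member we fixed, a contradiction. Theorem \ref{main} follows.

\begin{proof}[Proof of Theorem \ref{unram}]
Over the maximal unramified extension, $V$ has a point by Lang's theorem \cite{Lang}. Finite extensions of such a field are of the same type, so it again suffices to prove (\ref{goal}). We now take $n=\sum d_i+1$. Each counterexample is defined over a $p$-adic field $K$ containing the $\ell$th roots of unity, and remains a counterexample over every finite unramified extension of $K$.

In Steps 1 to 3 the inequality $n>\sum d_i^2$ was used only to apply Corollary \ref{function}. We use Lemma \ref{closed} instead. It makes $P'$ and $Q'$ rationally equivalent after an extension of $k_\infty$ of some finite degree $e$. This extension is the ultraproduct of the extensions of degree $e$ of the fields $k$. We replace each $K$ by its unramified extension of degree $e$, and the rest of the argument is unchanged.
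\end{proof}

\begin{thebibliography}{99}

\bibitem{ADK} D.~Abramovich, J.~Denef and K.~Karu. Weak toroidalization over non-closed fields. {\em Manuscripta Math.}, 142:257--271, 2013.

\bibitem{AK} J.~Ax and S.~Kochen. Diophantine problems over local fields. I. {\em Amer. J. Math.}, 87:605--630, 1965.

\bibitem{Bre} G.~E. Bredon. {\em Introduction to compact transformation groups}. Academic Press, New York, 1972.

\bibitem{CL} A.~Chatzistamatiou and M.~Levine. Torsion orders of complete intersections. {\em Algebra Number Theory}, 11:1779--1835, 2017.

\bibitem{CT08} J.-L. Colliot-Th\'el\`ene. Fibre sp\'eciale des hypersurfaces de petit degr\'e. {\em C. R. Math. Acad. Sci. Paris}, 346:63--65, 2008.

\bibitem{CT11} J.-L. Colliot-Th\'el\`ene. Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences. In {\em Arithmetic geometry}, Lecture Notes in Mathematics 2009, pages 1--44. Springer, 2011. Section numbers refer to arXiv:0809.1386.

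\bibitem{CC} J.-L. Colliot-Th\'el\`ene and D.~Coray. L'\'equivalence rationnelle sur les points ferm\'es des surfaces rationnelles fibr\'ees en coniques. {\em Compositio Math.}, 39:301--332, 1979.

\bibitem{CSS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P.~Swinnerton-Dyer. Intersections of two quadrics and Ch\^atelet surfaces. I. {\em J. Reine Angew. Math.}, 373:37--107, 1987.

\bibitem{Den} J.~Denef. Geometric proofs of theorems of Ax--Kochen and Er\v{s}ov. {\em Amer. J. Math.}, 138:181--199, 2016.

\bibitem{dFKX} T.~de Fernex, J.~Koll\'ar and C.~Xu. The dual complex of singularities. {\em Adv. Stud. Pure Math.}, 74:103--129, 2017.

\bibitem{FJ} M.~D. Fried and M.~Jarden. {\em Field arithmetic}. Third edition, Springer, Berlin, 2008.

\bibitem{Fuj} K.~Fujiwara. A proof of the absolute purity conjecture (after Gabber). {\em Adv. Stud. Pure Math.}, 36:153--183, 2002.

\bibitem{Ful} W.~Fulton. {\em Intersection theory}. Second edition, Springer, Berlin, 1998.

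\bibitem{Kato} K.~Kato. A Hasse principle for two dimensional global fields. {\em J. Reine Angew. Math.}, 366:142--183, 1986.

\bibitem{Kol} J.~Koll\'ar. A conjecture of Ax and degenerations of Fano varieties. {\em Israel J. Math.}, 162:235--251, 2007.

\bibitem{KS} J.~Koll\'ar and E.~Szab\'o. Rationally connected varieties over finite fields. {\em Duke Math. J.}, 120:251--267, 2003.

\bibitem{Lang} S.~Lang. On quasi algebraic closure. {\em Ann. of Math. (2)}, 55:373--390, 1952.

\bibitem{Laz} R.~Lazarsfeld. {\em Positivity in algebraic geometry I}. Springer, Berlin, 2004.

\bibitem{Lic} S.~Lichtenbaum. Duality theorems for curves over $p$-adic fields. {\em Invent. Math.}, 7:120--136, 1969.

\bibitem{Lip} J.~Lipman. Desingularization of two-dimensional schemes. {\em Ann. of Math. (2)}, 107:151--207, 1978.

\bibitem{Mad} D.~Madore. \'Equivalence rationnelle sur les hypersurfaces cubiques de mauvaise r\'eduction. {\em J. Number Theory}, 128:926--944, 2008.

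\bibitem{MS} A.~S. Merkurjev and A.~A. Suslin. $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism. {\em Math. USSR Izv.}, 21:307--340, 1983.

\bibitem{Pir} A.~Pirutka. $R$-equivalence on low degree complete intersections. {\em J. Algebraic Geom.}, 21:707--719, 2012.

\bibitem{Tian} Z.~Tian. Zero cycles on rationally connected varieties over Laurent fields. arXiv:2010.04996, 2020.

\bibitem{IHC} {\em The integral Hodge conjecture for one-cycles on rationally connected varieties}. Preprint, arXiv:2612.11775, 2026.

\end{thebibliography}

\end{document}
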